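\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\alpha}
\newcommand{\N}{\nabla}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\newcommand{\nm}[1]{\left\| #1 \right\|}

\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Vol}{Vol}

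\begin{document}

\title[Finite time collapse of generalized Ricci flow]{Finite time collapse of generalized Ricci flow on the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth solution of generalized Ricci flow on $S^4$ which is locally collapsing at a finite time. Thus Perelman's no local collapsing theorem does not extend to generalized Ricci flow in dimension four, even for exact torsion and positive generalized scalar curvature. After rescaling, the solution collapses to the round three-sphere at a logarithmic rate. At the scale of its maximal curvature it converges to the Taub-NUT metric.
\end{abstract}


\maketitle

\section{Introduction}

Most of what is known about singularities of Ricci flow rests on Perelman's no local collapsing theorem \cite[\S 4]{Perelman}. A family of metrics $g_t$ on $M^n$, defined for $t \in [0,T)$ with $T < \infty$, is \emph{locally collapsing at $T$} if there are times $t_i \to T$ and $g_{t_i}$-balls $B_i$ of bounded radii $r_i$ such that $|\Rm| \leq r_i^{-2}$ on $B_i$ and $r_i^{-n} \Vol(B_i) \to 0$. Using his entropy formula, Perelman showed that this never happens for Ricci flow on a closed manifold. Consequently blowup limits exist, and spaces such as the cigar soliton and the Taub-NUT metric are not among them. In this paper we show that the theorem fails for \emph{generalized Ricci flow} in dimension four, and that Taub-NUT does occur as a blowup limit.

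Generalized Ricci flow is the system
\begin{equation} \label{f:GRF}
\del_t g = -2 \Rc + \tfrac12 H^2, \qquad \del_t H = \Delta_d H
\end{equation}
for a metric $g$ and a closed three-form $H$. Here $H^2_{ij} = H_{ikl} H_j{}^{kl}$, $|H|^2 = \tr_g H^2$, and $\Delta_d = -(dd^* + d^*d)$. We refer to \cite{GRFbook} for background. Dimension four is of special interest, since there (\ref{f:GRF}) contains, up to gauge, the pluriclosed flow on complex surfaces \cite{ST}.

\subsection{Entropy and noncollapsing}

Streets \cite{Streets} showed that if $\phi$ solves the dilaton flow $(\del_t - \Delta) \phi = \frac16 |H|^2$, then lower bounds are preserved for the generalized scalar curvature
\[
R^{H,\phi} = R - \tfrac1{12} |H|^2 + 2 \Delta \phi - |\N \phi|^2.
\]
The corresponding entropy is
\[
\mathcal W(g,H,f,\sigma) = \int_M \left( \sigma R^{H,f} + f - n \right) (4 \pi \sigma)^{-\frac n2} e^{-f} dV_g,
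\]
and $\mu(g,H,\sigma)$ denotes its infimum over those $f$ for which $(4 \pi \sigma)^{-n/2} e^{-f} dV_g$ has unit mass. The evolution of $\mathcal W$ contains a term $-\frac16 |H|^2$ of the wrong sign. In \cite{Streets} this term is absorbed into an auxiliary function. This gives a monotone quantity and a Harnack estimate, whose geometric content depends on controlling the accumulated torsion.

Noncollapsing is known when such control is available. Garcia-Fernandez and Streets \cite[Chapter 6]{GRFbook} assume a torsion-bounding subsolution of the heat equation, and Li \cite{Li} extends Bamler's Nash entropy estimates assuming bounds on $H$. Li and Ye \cite[\S 4]{LiYe} record the general question as open, and give a noncollapsed singularity with no torsion-bounding function. For recent work on homogeneous singularities, including shrinking solitons and breathers with torsion, see \cite{Hom}.

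\subsection{A collapsing solution}

We write $A \sim B$ if $A/B \to 1$.

\begin{thm} \label{t:main} There is a smooth solution $(g_t,H_t)$ of generalized Ricci flow on $S^4 \times [0,T)$, with $T < \infty$, which has the following properties. Set
\[
\tau = T - t, \qquad \ell = \left( \frac{8 \tau}{|\log \tau|} \right)^{\frac12}.
\]
\begin{enumerate}
\item As $t \to T$, the spaces $(S^4, \ell^{-2} g_t)$ converge in the Gromov-Hausdorff sense to the unit round $S^3$, and
\[
\ell^{-4} \Vol(S^4,g_t) \sim \frac{16 \pi^4}{|\log \tau|}.
\]
\item There is $c_1 > 0$ such that for each $t$ near $T$ there is a point $q_t$ with
\[
|\Rm| + |H|^2 \leq (c_1 \ell)^{-2} \quad \text{on } B_{g_t}(q_t, c_1 \ell) \times [t - (c_1 \ell)^2, t].
\]
\item As $t \to T$ one has $\max |H|^2 \sim 3 \tau^{-1} |\log \tau|$, and $\max |\Rm|$ is comparable to $\tau^{-1} |\log \tau|^3$. The parabolic rescalings by the latter factor, based at a suitable fixed point, converge to the static flow of a Taub-NUT metric on $\RR^4$ with $H = 0$.
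\item There is a solution $\phi$ of the dilaton flow with $R^{H,\phi} > 0$ on $S^4 \times [0,T)$.
\end{enumerate}
\end{thm}

\begin{cor} \label{c:main} The solution of Theorem \ref{t:main} is locally collapsing at $T$, and
\[
\mu(g_t,H_t,\ell^2) \leq C - \log |\log \tau| \longrightarrow - \infty.
\]
Its products with flat tori are locally collapsing solutions with exact torsion in every dimension $n > 4$.
\end{cor}

\begin{rmk} The collapse occurs along a single solution, so it cannot be repaired by letting the noncollapsing constant depend on the initial data. In particular, no modification of the entropy can imply noncollapsing for all four-dimensional solutions. We do not settle the question in dimension three, or for pluriclosed flow. Our initial data are found by tuning one parameter, and we do not claim that the singularity is stable.
\end{rmk}

\subsection{Outline of the construction}

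The unit three-sphere with $H = 2\, dV$ is Bismut-flat, and so is a fixed point of (\ref{f:GRF}). Its size is held in place by the flux of $H$. We view $S^4$ as a circle fibration over this sphere, with two degenerate fibers. Let $k$ be the squared radius of the base, let the fibers have length of order $\eps \sqrt{k}$, and model the two degenerate fibers on Taub-NUT. Since $H^3(S^4) = 0$, the flux is no longer conserved. It leaks out through the Taub-NUT regions and the base shrinks. In the time variable $ds = dt/k$ one finds $\frac{d}{ds} \log k \approx - \eps$.

To first order in $\eps$ the fibers shrink at exactly the same relative rate as the base, so collapse is decided at the next order. There a role is played by the infinitesimal deformations of the Bismut-flat sphere, which correspond to spherical harmonics of degree two. If the base is deformed by the harmonic $\eps z$, we obtain to leading order
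\begin{equation} \label{f:ODE}
\frac{dz}{ds} = \eps \left( 8 \Pi(z^2) - z \right), \qquad \frac{d}{ds} \big( \log \eps + \eps z(p) \big) = \eps^2 z(p).
\end{equation}
Here $\Pi$ is the projection to harmonics of degree two, and $p$ is the position of a degenerate fiber. The first equation has a saddle point at which $z(p) = - \frac18$. At this point $\frac{d \eps}{ds} = - \frac18 \eps^3$. So $\eps$ tends to zero, but slowly enough that $\int k \, ds$ is finite.

The underlying ansatz is modeled on the Gibbons-Hawking construction with torsion over $S^3$ of Papadopoulos \cite{Pap}. We replace its harmonic function by a Green's function, which allows the manifold to close up. The infinitesimal deformations of the Bismut-flat $S^3$ and their integrability were studied by Lee \cite{Lee}. The quadratic term in (\ref{f:ODE}) is known in physics from current-current deformations of the $SU(2)$ Wess-Zumino-Witten model (cf. \cite{ISS}). The idea of letting an obstruction to gluing drive a flow is due to Brendle and Kapouleas \cite{BK}, and was developed further by Deruelle and Ozuch \cite{DO}. Foscolo \cite{Foscolo} used ALF bubbles to collapse Ricci-flat metrics to a three-dimensional limit.

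In \S \ref{s:approx} we build approximate solutions and compute their error. In \S \ref{s:linear} we derive the right-hand sides of (\ref{f:ODE}) and prove linear estimates which are uniform in $\eps$. In \S \ref{s:flow} we solve the flow on consecutive intervals of fixed length in $s$, and conclude by a shooting argument.

\section{Approximate shrinking solitons} \label{s:approx}

In this section we define a three-parameter family of pairs $(g,H)$ on $S^4$, and show that they solve the shrinking soliton equation up to an explicit error of order $\eps^2$. Throughout, $\eps > 0$ is small and constants are independent of $\eps$.

\subsection{The ansatz}

Let $\gamma$ be the unit round metric on $S^3 \subset \RR^4$. For tensors on $S^3$, the symbols $\N$, $\Delta$, $\tr$, $*$ and the dot product refer to $\gamma$, and $\av{u}$ is the average of $u$. Write points of $S^3$ as $(x_0,x_1,x_2,x_3) = (\cos \ga, \sin \ga \, \mathbf n)$ with $\mathbf n \in S^2$, and orient $S^3$ by $d\ga \wedge dV_{S^2}$. Let $p_{\pm}$ be the poles $x_0 = \pm 1$.

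Let $\Sigma \subset \mathbb C^2$ be the unit sphere, let $K$ generate the scalar circle action, and let $\theta$ be the one-form dual to $K$. The metric of $\Sigma$ is $\frac14 g_{S^2} + \theta^2$, and $d \theta = \frac12 dV_{S^2}$. Let $M \cong S^4$ be obtained from $[0,\pi] \times \Sigma \ni (\ga,\sigma)$ by collapsing the two ends, with charts $\sqrt{\ga}\, \sigma$ and $\sqrt{\pi - \ga}\, \sigma$ there. The Hopf map induces a smooth map $M \to S^3$, and we suppress pullbacks by it.

A tensor on $M$ is called \emph{invariant} if it is preserved by
\begin{itemize}
\item the preimage in $U(2)$ of the group $O(2) \subset SO(3)$ stabilizing the $x_1$-axis, and
\item the map $(\ga,\sigma_1,\sigma_2) \mapsto (\pi - \ga, - \bar\sigma_2, \bar\sigma_1)$.
\end{itemize}
The first group contains the circle action. The second map covers the antipodal map of $S^3$ and sends $\theta$ to $-\theta$. The invariant spherical harmonics of degree two form the space
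\[
\HH = \operatorname{span} \{Y_0, Y_1\}, \qquad Y_i = 4 x_i^2 - 1,
\]
with norm $|f| = \av{f^2}^{1/2}$. Each $f \in \HH$ satisfies $\Delta f = -8f$, is critical at $p_{\pm}$, and has a common value $f(p)$ at these two points.

Set
\[
G = \tfrac14 (\pi - 2 \ga) \cot \ga \geq 0, \qquad \beta = \frac{\pi \, d \ga}{4 \sin^2 \ga}.
\]
Then $\Delta G = 1 - \pi^2 (\delta_{p_+} + \delta_{p_-})$. Thus for smooth even functions $u$, and for $f \in \HH$,
\begin{equation} \label{f:green}
\av{G \Delta u} = \av{u} - u(p), \qquad \av{G f} = \tfrac18 f(p).
\end{equation}
With $J = \pi - 2 \ga + \sin 2\ga$ we have $dG = - J \, d\ga / (4 \sin^2 \ga)$. Hence
\begin{equation} \label{f:B0}
B_0 := dG \otimes dG - \beta \otimes \beta = \frac{J^2 - \pi^2}{16 \sin^4 \ga} \, d \ga^2 = O \left( \frac1{\sin \ga} \right).
\end{equation}

\begin{defn} Let $V = 1 + \eps G$ and $\Theta = \frac{\pi \eps}2 \theta$, so that $d \Theta = \eps * \beta$. For $f \in \HH$ with $|f| \leq 1$ define $\Phi_{\eps,f} = (g_{\eps,f}, H_{\eps,f})$ by
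\[
g_{\eps,f} = e^{2f} V \gamma + e^{2 f(p)} V^{-1} \Theta^2, \qquad H_{\eps,f} = \sqrt{4 - 2 \eps} \; e^{4f} V dV_{\gamma}.
\]
We write $(g_{\eps},H_{\eps}) = \Phi_{\eps,0}$.
\end{defn}

Near $\ga = 0$ put $m = \pi \eps/4$, $\zeta = \sqrt{\ga/m}\, \sigma \in \mathbb C^2$ and $\varrho = |\zeta|^2$. The other pole is treated by symmetry. For $\kappa > 0$ the Taub-NUT metric
\[
g^{TN}_{\kappa} = (\kappa + \varrho^{-1}) (d \varrho^2 + \varrho^2 g_{S^2}) + 4 (\kappa + \varrho^{-1})^{-1} \theta^2
\]
is a complete nonflat hyperk\"ahler metric on $\mathbb C^2$.

\begin{lemma} \label{l:core} The pair $\Phi_{\eps,f}$ is invariant. On $M$ the metric $g_{\eps}$ is smooth, $g_{\eps,f}$ is $C^3$, and $H_{\eps,f}$ is smooth and closed. On bounded sets in the coordinate $\zeta$, the metric $m^{-2} g_{\eps}$ is smooth in $(\zeta,\eps)$ up to $\eps = 0$, and
\[
m^{-2} g_{\eps} - g^{TN}_{1 - \eps/2} = O(\eps^2) \text{ in } C^{\infty}, \qquad m^{-2} \big( g_{\eps,f} - e^{2f(p)} g_{\eps} \big) = O(\eps^2 |f|) \text{ in } C^3.
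\]
\end{lemma}

\begin{proof} Let
\[
\lambda_1 = \varrho V = 1 + (1 - \tfrac{\eps}2) \varrho + O(\eps^2 \varrho^2), \qquad \lambda_2 = \frac{\sin^2 \ga}{\ga^2} = 1 + O(\eps^2 \varrho^2).
\]
Both are smooth in $(\varrho,\eps)$. Since $4 |d\zeta|^2 = \varrho^{-1} d\varrho^2 + \varrho g_{S^2} + 4 \varrho \theta^2$, we have
\[
m^{-2} g_{\eps} = 4 |d \zeta|^2 + \frac{\lambda_1 - 1}{\varrho} \, d \varrho^2 + \frac{\lambda_1 \lambda_2 - 1}{\varrho} \, \varrho^2 g_{S^2} + 4 \, \frac{\lambda_1^{-1} - 1}{\varrho} \, (\varrho \theta)^2.
\]
The tensors $d \varrho$, $\varrho \theta$ and $\varrho^2 g_{S^2}$ are polynomial in $\zeta$. Dropping the $O(\eps^2 \varrho^2)$ terms in $\lambda_1$ and $\lambda_2$ gives $g^{TN}_{1-\eps/2}$. This proves the claims on $g_{\eps}$.

Next, $g_{\eps,f} - e^{2f(p)} g_{\eps} = (e^{2f} - e^{2f(p)}) V \gamma$. The scalar factor is smooth and is $O(\eps^2 |f| |\zeta|^4)$. The $j$-th derivatives of $m^{-2} V \gamma = m^{-2} g_{\eps} - 4 (\varrho \theta)^2/(\varrho \lambda_1)$ are $O(|\zeta|^{-j})$. This gives the $C^3$ statement. Finally
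\begin{equation} \label{f:HK}
V dV_{\gamma} = \pm (2m)^{-1} i_K dV_{g_{\eps}},
\end{equation}
so $H_{\eps,f}$ is smooth. It is closed because away from the poles it is pulled back from a three-manifold.
\end{proof}

\subsection{Weighted norms and gauge fixing}

Let $r = \eps + \sin \ga$. On $\{\sin \ga \geq \eps\}$ we have $|\N^j (V-1)| \leq C_j \eps r^{-1-j}$ and $|\N^j d\Theta| \leq C_j \eps r^{-2-j}$. With Lemma \ref{l:core} this gives $|\N^j \Rm| \leq C_j r^{-2-j}$ for $g_{\eps}$ on all of $M$. Also $|dr|_{g_{\eps}} \leq 1$. Hence, for a fixed $c_0 > 0$, the pullback of $r(q)^{-2} g_{\eps}$ by $\exp_q$ has uniformly bounded geometry on the ball of $g_{\eps}$-radius $c_0 r(q)$. We compute H\"older seminorms $[\,\cdot\,]_{1/2,q}$ on these balls, so that the short fibers play no role. Using $g_{\eps}$ for all norms and derivatives, set
\[
\nm{\xi}_{j,\nu} = \sup_{q \in M} r^{\nu} \Big( \sum_{i \leq j} r^i |\N^i \xi| + r^{j + \frac12} [\N^j \xi]_{\frac12,q} \Big), \qquad \nm{\xi} = \nm{\xi}_{2,\frac14}, \qquad \nm{\xi}_* = \nm{\xi}_{0,\frac94}.
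\]
For tensors on $M \times [0,S]$ we write $\nm{\xi}_S$ and $\nm{\xi}_{*,S}$ for the corresponding parabolic H\"older norms. These use time intervals of length $r^2$ and count $\del_s$ as two derivatives.

The explicit formulas, written near the poles as in the proof of Lemma \ref{l:core}, give
\begin{equation} \label{f:param}
\nm{H_{\eps}}_{j,0} + \nm{\eps \del_{\eps} g_{\eps}}_{j,0} \leq C_j, \qquad \nm{\eps \del_{\eps} \Phi_{\eps,f}}_{2,0} + \nm{\del_f \Phi_{\eps,f}}_{2,0} \leq C.
\end{equation}
In particular, the norms $\nm{\cdot}$ defined by $\eps$ and $\eps'$ differ by at most a fixed factor $C_0$ when $\frac12 \leq \eps'/\eps \leq 2$.

For $\Phi = (g,H)$ let $\mathcal R(\Phi)$ be the right-hand side of (\ref{f:GRF}). Note that $\mathcal R(k \Phi) = \mathcal R(\Phi)$ for constants $k > 0$. We use the normalized, gauge-fixed flow
\begin{equation} \label{f:Q}
\del_s \Phi = \QQ_{\eps}(\Phi) := \mathcal R(\Phi) + L_X \Phi + \eps \Phi, \qquad X^l = g^{ij} \big( \Gamma(g) - \Gamma(g_{\eps}) \big)_{ij}^l.
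\end{equation}
Let $\LL_{\eps}$ be the linearization of $\QQ_{\eps}$ at $(g_{\eps},H_{\eps})$. Write $\Delta_L$ for the Lichnerowicz Laplacian and $\star$ for contractions. The two components of $(\LL_{\eps} - \eps)(w,\eta)$ have the form
\begin{equation} \label{f:L}
\Delta_L w + H_{\eps} \star \eta + H_{\eps} \star H_{\eps} \star w, \qquad \Delta_d \eta + \sum_{j=0}^2 \N^j H_{\eps} \star \N^{2-j} w.
\end{equation}
The principal part is triangular. Applying the local Schauder estimates first to $w$ and then to $\eta$, we obtain for solutions of $(\del_s - \LL_{\eps}) \xi = E$
\begin{align}
\nm{\xi}_S &\leq C \Big( \sup_{M \times [0,S]} r^{\frac14} |\xi| + \nm{E}_{*,S} + \nm{\xi(0)} \Big), \label{f:sch1}\\
\nm{\xi(S)} &\leq C \sup_{M \times [S-1,S]} r^{\frac14} |\xi| \qquad \text{if } E = 0 \text{ and } S \geq 1. \label{f:sch2}
\end{align}
Here $C$ is also independent of $S$. On each rescaled ball $r^2 \QQ_{\eps}$ is a second order operator with uniformly smooth coefficients. So for $\Phi$ in a fixed small $\nm{\cdot}_{2,0}$-neighborhood of $\Phi_{\eps,0}$,
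\begin{equation} \label{f:quad}
\nm{(D \QQ_{\eps}|_{\Phi} - \LL_{\eps}) \xi}_* \leq C \nm{\Phi - \Phi_{\eps,0}}_{2,0} \nm{\xi},
\end{equation}
and likewise in the parabolic norms.

As $\eps \to 0$, local covers of $(g_{\eps},H_{\eps})$ converge smoothly, away from the poles, to the Bismut-flat cylinder
\[
N = S^3 \times \RR, \qquad \Phi_N = (\gamma + dx^2, \ 2 \, dV_{\gamma}).
\]
An invariant pair $\xi$ on $M$ determines a translation invariant pair $\underline{\xi}$ on $N$, defined away from the poles. It is obtained by replacing the orthonormal coframe $(V^{1/2} e^i, V^{-1/2} \Theta)$ by $(e^i,dx)$, where $e^i$ is a $\gamma$-orthonormal coframe. The pair $\underline{\xi}$ is also preserved by $O(2)$, and by the antipodal map combined with $x \mapsto -x$. We again call such pairs invariant. We decompose translation invariant pairs $(w,\eta)$ into tensors on $S^3$ by
\begin{equation} \label{f:decomp}
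w = w_0 + A \otimes dx + dx \otimes A + \psi \, dx^2, \qquad \eta = v \, dV_{\gamma} + (*Z) \wedge dx.
\end{equation}

\subsection{The error term}

\begin{prop} \label{p:error} For $z \in \HH$ with $|z| \leq 1$, the error $E_{\eps,z} = \QQ_{\eps}(\Phi_{\eps,\eps z})$ satisfies $\nm{E_{\eps,z}}_{0,2} \leq C \eps^2$. If $\eps_i \to 0$ and $z_i \to z$, then a subsequence of $\eps_i^{-2} \underline{E}_{\eps_i,z_i}$ converges away from the poles to $E_z + L_{X'} \Phi_N$. Here $X'$ is a translation invariant vector field with $|X'| + \sin \ga \, |\N X'| \leq C$, and $E_z$ has components
\begin{equation} \label{f:Ez}
\begin{split}
w_0 &= (32 z^2 - 6z - \tr B_0) \gamma + 2 \, dz \otimes dz + B_0 - 2 G \N^2 z,\\
\psi &= 2z + 2G + \tr B_0,\\
v &= 2 \psi + 16 G z - 6 \N G \cdot \N z.
\end{split}
\end{equation}
\end{prop}

\begin{proof} Let $f = \eps z$ and $\Phi = (g,H) = \Phi_{\eps,f}$. First consider a component of $\{\sin \ga \leq 10 \eps\}$. Let $g' = m^2 g^{TN}_{1 - \eps/2}$. By Lemma \ref{l:core} and (\ref{f:HK}), we change $g_{\eps}$, $g$ and $H$ by $O(\eps^2)$ in scale invariant $C^3$ norms if we replace them by $g'$, $e^{2f(p)} g'$ and a constant multiple of $i_K dV_{g'}$. After this replacement $\Rc$ and $X$ vanish. So does $\Delta_d H$, because a Killing one-form on a Ricci-flat manifold is annihilated by $\Delta_d$. The remaining terms $H^2$ and $\eps \Phi$ are bounded. Thus $E_{\eps,z} = O(1) = O(\eps^2 r^{-2})$ in this region.

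Now consider $\{\sin \ga \geq \eps\}$. Here all $O$-terms are understood to hold with scale invariant bounds on their derivatives. Write
\[
g = V \hat g + V^{-1} \hat\Theta^2, \qquad H = h V dV_{\hat g}, \qquad d \hat\Theta = \hat{*} \omega,
\]
where $\hat g = e^{2f} \gamma$, $\hat\Theta = e^{f(p)} \Theta$, $h = \sqrt{4 - 2\eps}\, e^f$ and $\omega = \eps e^{f(p) - f} \beta$. Put
\[
B = V^{-2} (dV \otimes dV - \omega \otimes \omega), \qquad \EE = V^{-1} \hat\Delta V - \tr_{\hat g} B.
\]
For a circle bundle metric $g_B + \lambda^2 \hat\Theta^2$ with curvature $\Omega$ over a three-manifold, the horizontal, vertical and mixed parts of $\Rc$ are
\[
\Rc_{g_B} - \lambda^{-1} \N^2 \lambda - \tfrac12 \lambda^2 \Omega^2, \qquad - \lambda^{-1} \Delta \lambda + \tfrac14 \lambda^2 |\Omega|^2, \qquad \pm \tfrac12 \lambda^{-2} * d (\lambda^3 * \Omega),
\]
where in this display all operators are those of $g_B$. Take $g_B = V \hat g$ and $\lambda = V^{-1/2}$. The formula for conformal change gives
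\begin{equation} \label{f:ricci}
-2 \Rc_g = -2 \Rc_{\hat g} + \EE \hat g + B - V^{-2} \EE \, \hat\Theta^2 + \text{mixed terms}, \qquad \tfrac12 H^2 = h^2 \hat g.
\end{equation}
The mixed terms are a bounded multiple of $d(V^{-2} \omega) = - V^{-2} df \wedge \omega$. This is $O(\eps^2 r^{-1})$, since $f - f(p) = O(\eps r^2)$. Orient $M$ so that $*_g H = h V^{-1} \hat\Theta$. Then
\[
\Delta_d H = d *_g d *_g H = d \left( V \hat{*} d (h/V) + h V^{-2} \omega \wedge \hat\Theta \right) = \left( \hat\Delta h - \hat g(dh, d \log V) - h \EE \right) dV_{\hat g},
\]
where we used that $h V^{-2} \omega$ is closed.

Next we compute $X$. Let $e^0 = V^{-1/2} \Theta$, so that $\N^{g_{\eps}} e^0 = O(\eps r^{-2})$. We have
\[
e^{-2f(p)} g = g_{\eps} + w, \qquad w = (e^{2(f - f(p))} - 1)(g_{\eps} - e^0 \otimes e^0).
\]
Up to $O(\eps^2)$, the field $X$ is therefore dual to $\divg_{g_{\eps}} w - \frac12 d \tr_{g_{\eps}} w$, and hence to $2 \, df - 3 \, df$. So $X = U + O(\eps^2)$, where $U$ is the horizontal lift of $- \hat\N f$. The term $L_{X-U} \Phi$ is $O(\eps^2 r^{-1})$, and gives $L_{X'} \Phi_N$ in the limit. The mixed part of $L_U g$ is a bounded multiple of $i_U d \hat\Theta = O(\eps^2 r^{-1})$.

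It remains to compute three parts of $\mathcal R(\Phi) + L_U \Phi + \eps \Phi$: the horizontal symmetric tensor, the coefficient of $V^{-1} \hat\Theta^2$, and the coefficient of $dV_{\hat g}$. They are
\begin{equation} \label{f:three}
\begin{split}
& -2 (\Rc_{\hat g} + \hat\N^2 f) + h^2 \hat g - 2 \eps G \hat\N^2 f + B + (\EE + U(V) + \eps V) \hat g,\\
& \eps - V^{-1} (\EE + U(V)),\\
& - \eps G \hat\Delta h - \hat g(dh, dV + d \log V) + h (\eps V - \EE).
\end{split}
\end{equation}
In the last line we used $L_U H = - \divg_{\hat g} (V \hat\N h) \, dV_{\hat g}$. Since $\Delta f = -8f$,
\[
\Rc_{\hat g} + \hat\N^2 f = (2 + 8f) \gamma - df \otimes df, \qquad h^2 \hat g = (4 - 2\eps) e^{4f} \gamma.
\]
Also $\hat\Delta V = e^{-2f} (\eps + \N f \cdot \N V)$. Using (\ref{f:B0}) we obtain, modulo $O(\eps^3 r^{-2})$,
\[
B = \eps^2 B_0, \qquad U(V) = - \eps^2 \N G \cdot \N z, \qquad \EE + U(V) = \eps - \eps^2 (2z + G + \tr B_0).
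\]
Substitute these into (\ref{f:three}). The terms of orders $1$ and $\eps$ cancel, and what remains is $\eps^2$ times (\ref{f:Ez}), up to $O(\eps^3 r^{-2})$. As the expressions in (\ref{f:Ez}) are $O(r^{-1})$, the proposition follows.
\end{proof}

\section{The linearized flow} \label{s:linear}

In this section we identify the neutral modes of the linearized flow on the cylinder, and compute the component of the error along them. We then show that the Taub-NUT regions contribute no further invariant modes. This leads to estimates on $M$ which are uniform in $\eps$.

\subsection{The Bismut-flat cylinder}

Let $\LL_0$ be the linearization of $\mathcal R(\Phi) + L_X \Phi$ at $\Phi_N$, with $X$ defined using the background $\gamma + dx^2$. We let it act on translation invariant pairs, and so regard it as an operator on $S^3$. Its principal part is triangular, as in (\ref{f:L}), so it becomes strongly elliptic after multiplying $\eta$ by a small constant. Hence it has compact resolvent and generates an analytic semigroup on $L^2$.

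\begin{defn} For $Y \in \HH$ let $W_Y = \frac14 \N^2 Y + Y \gamma$, so that $\tr W_Y = Y$. For an integrable pair $\xi$ as in (\ref{f:decomp}), define $P \xi = (a,b,c) \in \RR \times \RR \times \HH$ by
\[
a = \tfrac12 \av{v}, \qquad b + c(p) = \tfrac12 (\av{\psi} - a), \qquad 6 \av{cY} = \av{w_0 \cdot W_Y + \tfrac12 v Y} \quad \text{for all } Y \in \HH.
\]
For an invariant pair $\xi$ on $M$ set $P_{\eps} \xi = P \underline{\xi}$.
\end{defn}

Since $(\sin \ga)^{-9/4}$ is integrable on $S^3$, we have $|P_{\eps} \xi| \leq C \nm{\xi}_*$.

\begin{lemma} \label{l:cyl} One has $P \LL_0 = 0$, and $P (L_{X'} \Phi_N) = 0$ for every translation invariant vector field $X'$ of class $W^{1,1}$. Moreover there is $\delta > 0$ such that every invariant $\xi \in L^2$ with $P \xi = 0$ satisfies
\[
\nm{e^{s \LL_0} \xi}_{C^0} \leq C e^{- \delta s} \nm{\xi}_{L^2} \qquad \text{for } s \geq 1.
\]
\end{lemma}

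\begin{proof} The form $H = 2 \, dV_{\gamma}$ is parallel. Varying the Christoffel symbols in $\N^i H_{ijk}$ shows that the second component of $\LL_0(w,\eta)$ is $\Delta_d \eta - d \mathcal T$, where
\[
\mathcal T_{jk} = H_{ilk} \N_i w_{lj} - H_{ilj} \N_i w_{lk}.
\]
The first component is $\Delta_L w$ plus the variation of $\frac12 H^2$. It follows that $\del_s \xi = \LL_0 \xi$ splits into three independent systems. The first two are
\begin{equation} \label{f:easy}
\del_s \psi = \Delta \psi, \qquad \text{and} \qquad \del_s A = \Delta_d A + 2 Z, \quad \del_s Z = \Delta_d Z + 2 \curl^2 A.
\end{equation}
The third, for $(w_0,v)$, is the linearized gauge-fixed flow at $(S^3,\gamma,2\,dV_{\gamma})$.

In dimension three, with $H = h \, dV_g$, the flow (\ref{f:GRF}) has $\del_t g = -2\Rc + h^2 g$ and
\[
\del_t h = \Delta h + (R - \tfrac32 h^2) h, \qquad \del_t R = \Delta R + 2 |\Rc|^2 - h^2 R - 2 \Delta h^2.
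\]
The variations of $h$ and $R$ are $h' = v - \tr w_0$ and $R' = \divg \divg w_0 - \Delta \tr w_0 - 2 \tr w_0$. They are gauge invariant, since $h = 2$ and $R = 6$ are constant. With $\chi = R' - 6h'$ we obtain
\begin{equation} \label{f:scalars}
\del_s h' = \Delta h' + 2 \chi, \qquad \del_s \chi = \Delta \chi - 8 \chi - 8 \Delta h'.
\end{equation}
Integration by parts gives, for $Y \in \HH$,
\begin{equation} \label{f:conserved}
\av{\chi + 4h'} = -4a, \qquad \av{(\chi + 8h') Y} = 24 \av{cY}.
\end{equation}
These quantities and $\av{\psi}$ are conserved by (\ref{f:easy}) and (\ref{f:scalars}), and they vanish on $L_{X'} \Phi_N$. This proves the first two claims for smooth data, and the general case follows by density.

For the decay estimate it suffices to show that an invariant complex solution of $\LL_0 \xi = \lambda \xi$ with $P \xi = 0$ and $\operatorname{Re} \lambda \geq 0$ vanishes. First, $\psi$ is constant with mean zero, so $\psi = 0$. On exact forms the system for $(A,Z)$ has negative spectrum. On coexact eigenforms of $\curl^2$ with eigenvalue $j^2$, where $j = 2,3,\dots$, its eigenvalues are $-j^2 \pm 2j$. These are negative unless $j = 2$, in which case the forms are dual to Killing fields. Since $O(2)$ fixes no nonzero vector in $\mathfrak{so}(4) = \RR^3 \oplus \RR^3$, we get $A = Z = 0$.

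The functions $h'$ and $\chi$ are even. On harmonics of degree $j$ the eigenvalues of (\ref{f:scalars}) are $-j(j-2)$ and $-(j+2)(j+4)$. So only the null vectors remain. These have $\chi = 0$ for $j = 0$ and $\chi = 4h'$ for $j = 2$, and both are excluded by (\ref{f:conserved}). Thus $h' = 0$, and the equation for $w_0$ becomes
\[
\lambda w_0 = \Delta_L w_0 + 4 w_0 = \Delta w_0 - 2 w_0 + 2 (\tr w_0) \gamma.
\]
The trace-free part of $w_0$ therefore vanishes. The trace equals $v$, which is even, has mean zero, and solves $\lambda v = \Delta v + 4v$. It vanishes as well.
\end{proof}

\subsection{The obstruction}

The next lemma shows that $P_{\eps}$ measures changes of scale, of $\log \eps$, and of $f$.

\begin{lemma} \label{l:mod} Let $|f| \leq \eps$, let $\mathbf p = (a,b,c)$ be small, and put $D = e^a \Phi_{e^b \eps, f + c} - \Phi_{\eps,f}$. Then $\nm{D} \leq C |\mathbf p|$, and $P_{\eps} D = \mathbf p + o(|\mathbf p|)$ as $(\eps,\mathbf p) \to 0$.
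\end{lemma}

\begin{proof} By (\ref{f:param}) we have $\nm{D}_{2,0} \leq C |\mathbf p|$. On compact sets away from the poles, $\underline D$ agrees up to $o(|\mathbf p|)$ with the pair whose nonzero components are
\[
w_0 = (a + 2c) \gamma, \qquad \psi = a + 2b + 2 c(p), \qquad v = 2a + 8c.
\]
The image of this pair under $P$ is $(a,b,c)$. Now apply dominated convergence.
\end{proof}

Let $\Pi$ be the $L^2$ projection to $\HH$, and define
\[
F(z) = 8 \Pi(z^2) - z.
\]

\begin{prop} \label{p:obstruction} As $\eps \to 0$ one has, uniformly for $|z| \leq 1$,
\[
\eps^{-2} P_{\eps} E_{\eps,z} = \big( O(1), \ z(p) - F(z)(p) + o(1), \ F(z) + o(1) \big).
\]
\end{prop}

\begin{proof} By Proposition \ref{p:error}, Lemma \ref{l:cyl} and dominated convergence, it suffices to compute $(a,b,c) = P E_z$. By (\ref{f:green}) we have $\av{\N G \cdot \N z} = 8 \av{Gz} = z(p)$. Thus $a = \av{\psi} - 2 z(p)$, and so
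\[
b + c(p) = z(p).
\]
It remains to show $c = F(z)$. Write $6 \av{cY} = I_2 + I_1 + I_0$, where $I_j$ has degree $j$ in $z$.

Integration by parts gives $\av{Y |\N z|^2} = \av{z \N z \cdot \N Y} = 4 \av{z^2 Y}$, and then
\[
\av{\N^2 Y (\N z, \N z)} = 8 \av{z \N z \cdot \N Y} - 4 \av{Y |\N z|^2} = 16 \av{z^2 Y}.
\]
Hence
\[
I_2 = \av{32 z^2 Y + 2 W_Y(\N z,\N z)} = 48 \av{z^2 Y}.
\]

The Bochner formula gives $\Delta (\N z \cdot \N Y) = 2 \N^2 z \cdot \N^2 Y - 12 \N z \cdot \N Y$. Therefore
\begin{align*}
I_1 &= \av{ -4 zY - 2 G \N^2 z \cdot W_Y + 8 G z Y - 3 Y \N G \cdot \N z}\\
&= -4 \av{zY} + \av{G \left( - \tfrac12 \N^2 z \cdot \N^2 Y + 3 \N z \cdot \N Y \right)}\\
&= -4 \av{zY} - \tfrac14 \av{G \Delta (\N z \cdot \N Y)} = -6 \av{zY}.
\end{align*}
The last step uses (\ref{f:green}) and the vanishing of $\N z$ at the poles.

Finally $I_0 = \av{B_0 \cdot W_Y} + 2 \av{GY}$. Since $B_0$ and $G$ are $SO(3)$-invariant, we may average $Y$ over $SO(3)$, and so it suffices to take $Y = Y_0 = 1 + 2 \cos 2\ga$. Then $W_Y(\del_{\ga},\del_{\ga}) = 1$ and $2 \av{GY} = \frac34$. Using $J' = -4 \sin^2 \ga$ and integrating by parts twice,
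\[
\av{B_0 \cdot W_Y} = \frac1{8\pi} \int_0^{\pi} \frac{J^2 - \pi^2}{\sin^2 \ga} \, d\ga = - \frac1{\pi} \int_0^{\pi} J \sin \ga \cos \ga \, d \ga = - \frac2{\pi} \int_0^{\pi} \sin^4 \ga \, d\ga = - \frac34.
\]
So $I_0 = 0$, and $c = 8 \Pi(z^2) - z$.
\end{proof}

\begin{rmk} The cancellation $I_0 = 0$ says that $\eps$ does not drift, to this order, when $z = 0$. We expect that this reflects exact shrinking solitons coming from the $U(2)$-invariant Einstein-Weyl structures on $S^4$ (cf. \cite{Ferreira, MPPS}). We do not use this.
\end{rmk}

\subsection{Liouville theorems at the poles}

We will repeatedly use the following fact.
\begin{itemize}
\item[$(\dagger)$] On $\RR^3$ or Taub-NUT, a bounded nonnegative subsolution of the heat equation on $(-\infty,0]$ vanishes if it tends to zero at spatial infinity uniformly in time.
\end{itemize}
Indeed, by the maximum principle it is bounded by $e^{s \Delta} u$ for every $s > 0$, where $u$ is a fixed bounded function tending to zero at infinity. The heat kernel tends to zero as $s \to \infty$ by \cite{LiYau}.

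\begin{lemma} \label{l:TN} Let $w$ be a bounded solution of $\del_s w = \Delta_L w$ on $(\mathbb C^2, g_1^{TN}) \times (-\infty,0]$ which tends to zero at spatial infinity uniformly in time. If $w$ is preserved by the preimage of $O(2)$ in $U(2)$, then $w = 0$.
\end{lemma}

\begin{proof} Write $g_1^{TN} = V_0 |dy|^2 + V_0^{-1} \vartheta^2$, with $y \in \RR^3$, $V_0 = 1 + |y|^{-1}$ and $\vartheta = 2\theta$. In this proof $*$ is the Euclidean Hodge star, oriented so that $d \vartheta = * dV_0$. The parallel K\"ahler forms are $\omega_j = \vartheta \wedge dy_j - V_0 * dy_j$, and we declare them self-dual.

By $(\dagger)$ the trace of $w$ vanishes. Composition gives a parallel isomorphism from $\Lambda^+ \otimes \Lambda^-$ to the trace-free symmetric tensors. So $w = \sum_j \omega_j \circ \kappa_j$ for circle invariant anti-self-dual forms $\kappa_j$. Since the $\omega_j$ are parallel, $\Delta_L (\omega_j \circ \kappa_j) = \omega_j \circ \Delta_d \kappa_j$, and thus $\del_s \kappa_j = \Delta_d \kappa_j$. The one-forms $d^* \kappa_j$ also solve the Hodge heat equation, and they decay uniformly by interior estimates. As $\Rc = 0$, the functions $|d^* \kappa_j|^2$ are subsolutions, so they vanish by $(\dagger)$. Hence each $\kappa_j$ is closed.

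A closed circle invariant anti-self-dual form can be written as $\kappa = \vartheta \wedge du + V_0 * du$ for a function $u$ on $\RR^3 \setminus \{0\}$, and $d \kappa = 0$ says that $V_0 u$ is harmonic. The norm $|\kappa|$ is a constant multiple of the Euclidean norm of $du$. So for $\kappa = \kappa_j$ the function $V_0 u$ is $O(|y|^{-1})$ at the origin and $o(|y|)$ at infinity. It is therefore a combination of $1$ and $|y|^{-1}$, and $du$ is a multiple of $d (V_0^{-1})$.

Thus all $\kappa_j$ are multiples of a single $U(2)$-invariant form $\kappa_0$, and $w = \omega \circ \kappa_0$ with $\omega$ parallel and self-dual. The group $U(2)$ acts on such forms $\omega$ through the standard representation of $SO(3)$, in which $O(2)$ fixes no nonzero vector. So $w = 0$.
\end{proof}

\begin{lemma} \label{l:noconc} Let $\eps_i \to 0$, and let $\xi_i$ be invariant solutions of $(\del_s - \LL_{\eps_i}) \xi_i = E_i$ on $M \times [0,S]$ with $\nm{\xi_i}_S \leq C$ and $\nm{E_i}_{*,S} \to 0$. Let $(q_i,s_i)$ be points with $r(q_i) \to 0$. If either $\xi_i(0) = 0$ for all $i$, or $s_i \geq 1$ for all $i$, then $r^{1/4} |\xi_i| (q_i,s_i) \to 0$.
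\end{lemma}

\begin{proof} If $\xi_i(0) = 0$, extend $\xi_i$ and $E_i$ by zero to negative times. Let $r_i = r(q_i)$. Rescale lengths by $r_i^{-1}$, rescale $s - s_i$ by $r_i^{-2}$, and multiply the orthonormal components of $\xi_i$ by $r_i^{1/4}$. Along a subsequence we obtain, as follows, a locally uniform limit $(w,\eta)$ defined for all $s \leq 0$.

If $r_i/\eps_i$ is bounded, then by Lemma \ref{l:core} the limit lives on a multiple of $g_1^{TN}$ and is bounded by $C(1 + \varrho)^{-1/4}$. If $r_i/\eps_i \to \infty$, we take the limit of $\underline{\xi}_i$. It is a translation invariant pair on the flat space $(\RR^3 \setminus \{0\}) \times \RR$, bounded by $C |y|^{-1/4}$. In both cases the torsion terms in the first component of (\ref{f:L}) acquire a factor $r_i^2$. So the limit satisfies $\del_s w = \Delta_L w$, weakly and hence smoothly. If $w = 0$, it also satisfies $\del_s \eta = \Delta_d \eta$.

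In the first case $w = 0$ by Lemma \ref{l:TN}. Then $\eta$ is dual to a one-form solving the Hodge heat equation, so $\eta = 0$ by $(\dagger)$. In the second case the components of $w$ solve the heat equation across $y = 0$, because cutting off a test function at radius $\rho$ produces an error $O(\rho^{3/4})$. They are then bounded by interior estimates, and vanish by $(\dagger)$. The same argument then applies to $\eta$. Thus every subsequential limit vanishes, which proves the claim.
\end{proof}

\subsection{Uniform estimates}

\begin{prop} \label{p:linear} The following hold for invariant pairs.
\begin{enumerate}
\item $|P_{\eps} \LL_{\eps} \xi| \leq o(1) \nm{\xi}$ as $\eps \to 0$.
\item For each $S > 0$ there is $C_S$ such that, for all small $\eps$,
\[
\nm{\xi}_S \leq C_S \left( \nm{\xi(0)} + \nm{(\del_s - \LL_{\eps}) \xi}_{*,S} \right).
\]
\item For each $\nu > 0$ there are $S$ and $C$ such that, for all small $\eps$,
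\[
\nm{e^{S \LL_{\eps}} \xi} \leq \nu \nm{\xi} + C |P_{\eps} \xi|.
\]
\end{enumerate}
\end{prop}

\begin{proof} Suppose $\eps_i \to 0$ and $\nm{\xi_i} \leq 1$. A subsequence of $\underline{\xi}_i$ converges in $C^2_{loc}$ away from the poles. The limit satisfies $|\N^j \xi_{\infty}| \leq C (\sin \ga)^{-j - 1/4}$ for $j \leq 2$, and so $\xi_{\infty} \in W^{1,2} \cap W^{2,1}(S^3)$. By dominated convergence, $P_{\eps_i} \xi_i \to P \xi_{\infty}$ and $P_{\eps_i} \LL_{\eps_i} \xi_i \to P \LL_0 \xi_{\infty} = 0$. This proves (1).

In the same way, a sequence of solutions as in Lemma \ref{l:noconc} subconverges to a weak solution of $\del_s \xi = \LL_0 \xi$ on all of $S^3 \times [0,S]$. The limit is bounded in $W^{1,2}$ and continuous in $L^2$, so it equals $e^{s \LL_0} \xi_{\infty}(0)$.

For (2) we may assume $\xi(0) = 0$, since we can subtract $\xi(0)$ and $\nm{\LL_{\eps} \xi(0)}_* \leq C \nm{\xi(0)}$. If the claim fails, there are $\eps_i \to 0$ and solutions with $\xi_i(0) = 0$, $\nm{\xi_i}_S = 1$ and $\nm{E_i}_{*,S} \to 0$. The limit away from the poles is zero. With Lemma \ref{l:noconc} this gives $\sup r^{1/4} |\xi_i| \to 0$, contradicting (\ref{f:sch1}).

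For (3), fix $S \geq 2$ and suppose that no constant $C$ works. Then there are $\eps_i \to 0$ and solutions of $\del_s \xi_i = \LL_{\eps_i} \xi_i$ with
\[
\nm{\xi_i(0)} = 1, \qquad \nm{\xi_i(S)} > \nu + i \, |P_{\eps_i} \xi_i(0)|.
\]
By (2) the norms $\nm{\xi_i}_S$ are bounded, and so $P \xi_{\infty}(0) = 0$. Also $\nm{\xi_{\infty}(0)}_{L^2} \leq C$. Lemmas \ref{l:cyl} and \ref{l:noconc} together with (\ref{f:sch2}) now give $\nu \leq C e^{-\delta (S-1)}$, with $C$ independent of $S$. This is false for large $S$.
\end{proof}

\section{The collapsing solution} \label{s:flow}

In this section we run (\ref{f:Q}) for a fixed time, update the parameters, and repeat. The parameters obey a discrete version of (\ref{f:ODE}), and we select an orbit which converges to the saddle point. From now on $S$ is the number given by Proposition \ref{p:linear}(3) with $\nu = 1/(4C_0)$.

\subsection{One step of the flow}

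Given $\Lambda > 0$, call $(\eps,z,\xi)$ \emph{admissible} if $z \in \HH$, the pair $\xi$ is invariant with closed three-form component, and
\[
|z| \leq 1, \qquad \nm{\xi} \leq \Lambda \eps^2, \qquad |P_{\eps} \xi| \leq \eps^2.
\]

\begin{prop} \label{p:step} There is $\Lambda$ such that the following holds for every admissible triple with $\eps$ sufficiently small. The solution of (\ref{f:Q}) with $\Phi(0) = \Phi_{\eps,\eps z} + \xi$ exists on $[0,S]$. It is invariant, is smooth for $s > 0$, has closed torsion, and satisfies
\begin{equation} \label{f:close}
\nm{\Phi - \Phi_{\eps,\eps z}}_S \leq C \eps^2.
\end{equation}
Moreover $\Phi(S) = e^a (\Phi_{\eps',\eps' z'} + \xi')$, where $(a,\eps',z',\xi')$ depends continuously on $(\eps,z,\xi)$. One has $\nm{\xi'} \leq \Lambda \eps'^2$ in the norm defined by $\eps'$, and $P_{\eps'} \xi' = o(\eps^2)$. Finally
\begin{equation} \label{f:update}
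\big( a, \ \log (\eps'/\eps), \ \eps' z' - \eps z \big) = P_{\eps} \xi + S P_{\eps} E_{\eps,z} + o(\eps^2).
\end{equation}
The $o$-terms are uniform over admissible triples.
\end{prop}

\begin{proof} In this proof $C$ is independent of $\Lambda$, and $\eps$ is small depending on $\Lambda$. For $\Psi = \Phi - \Phi_{\eps,\eps z}$ the equation reads
\[
(\del_s - \LL_{\eps}) \Psi = E_{\eps,z} + \mathcal N(\Psi), \qquad \Psi(0) = \xi,
\]
where $\mathcal N(\Psi) = \QQ_{\eps}(\Phi_{\eps,\eps z} + \Psi) - E_{\eps,z} - \LL_{\eps} \Psi$. Note that $\mathcal N(0) = 0$ and $\nm{\Psi}_{2,0} \leq \eps^{-1/4} \nm{\Psi}$. By (\ref{f:param}) and (\ref{f:quad}), on the ball $\nm{\Psi}_S \leq \eps^{5/4}$ the map $\mathcal N$ has Lipschitz constant at most $C \eps$ from $\nm{\cdot}_S$ to $\nm{\cdot}_{*,S}$. Propositions \ref{p:error} and \ref{p:linear}(2) and the contraction principle give an invariant solution, depending continuously on the data, with
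\[
\nm{\Psi}_S \leq C (1 + \Lambda) \eps^2, \qquad \nm{\mathcal N(\Psi)}_{*,S} \leq C (1 + \Lambda) \eps^3.
\]
It is smooth for $s > 0$ by parabolic regularity. The form $dH$ solves a homogeneous linear parabolic equation with zero initial value, so it vanishes.

Split $\Psi$ into $e^{s \LL_{\eps}} \xi$ and a solution with zero initial value. Parts (2) and (3) of Proposition \ref{p:linear} give
\[
\nm{\Psi(S)} \leq \Big( \frac{\Lambda}{4 C_0} + C \Big) \eps^2.
\]
Applying $P_{\eps}$ to the equation and using part (1), we find
\[
(a,b,c) := P_{\eps} \Psi(S) = P_{\eps} \xi + S P_{\eps} E_{\eps,z} + o(\eps^2).
\]
In particular $|(a,b,c)| \leq C \eps^2$. Define $\eps' = e^b \eps$ and $\eps' z' = \eps z + c$, so that (\ref{f:update}) holds. Then $e^a \xi' = \Psi(S) - D$, with $D$ as in Lemma \ref{l:mod}. That lemma gives $P_{\eps} \xi' = o(\eps^2)$. It also gives, in the norm defined by $\eps'$,
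\[
\nm{\xi'} \leq e^{-a} \Big( \frac{\Lambda}4 + C \Big) \eps^2.
\]
Choosing $\Lambda = 4C$ yields $\nm{\xi'} \leq \Lambda \eps'^2$. Lastly, the coframes defining $P_{\eps}$ and $P_{\eps'}$ differ by factors $1 + O(|b|)$, so $P_{\eps'} \xi' = o(\eps^2)$.
\end{proof}

\subsection{Choice of initial data}

Starting from $(\eps_0,z_0,0)$, we iterate Proposition \ref{p:step} for as long as $|z_n| \leq 1$ and $\eps_n \leq \eps_0$. This produces triples $(\eps_n,z_n,\xi_n)$, solutions $\Phi_n(s)$, and numbers $a_n = O(\eps_n^2)$ with $\Phi_n(S) = e^{a_n} \Phi_{n+1}(0)$. At every stage $P_{\eps_n} \xi_n = o(\eps_n^2)$. So (\ref{f:update}) and Proposition \ref{p:obstruction} give
\begin{equation} \label{f:discrete}
\begin{split}
z_{n+1} &= z_n + S \eps_n \big( F(z_n) + o(1) \big),\\
\log \eps_{n+1} &= \log \eps_n + S \eps_n^2 \big( z_n(p) - F(z_n)(p) + o(1) \big),
\end{split}
\end{equation}
where $o(1)$ tends to zero with $\eps_n$, uniformly over all such orbits.

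\begin{prop} \label{p:orbit} For each sufficiently small $\eps_0$ there is $z_0$ for which the iteration continues for all $n$, and
\[
z_n \to \tfrac18 Y_1, \qquad \eps_n \sim 2 (Sn)^{-\frac12}.
\]
\end{prop}

\begin{proof} The function $Y_i$ is the Chebyshev polynomial $U_2(x_i)$. The $U_j(x_i)$ are harmonics of degree $j$, and $U_2^2 = 1 + U_2 + U_4$. Hence $\av{Y_i^2} = 1$ and $\Pi(Y_i^2) = Y_i$. Since $\av{Y_0 Y_1} = - \frac13$, it follows that $\Pi(Y_0 Y_1) = - \frac12 (Y_0 + Y_1)$. Thus $z_* = \frac18 Y_1$ satisfies
\[
F(z_*) = 0, \qquad z_*(p) = - \tfrac18.
\]
The derivative $DF|_{z_*}(z) = 2 \Pi(Y_1 z) - z$ has eigenvectors $Y_1$ and $3 Y_0 + Y_1$, with eigenvalues $1$ and $-2$.

Write $z = z_* + u^+ Y_1 + u^- (3Y_0 + Y_1)$ and $d = \max |u^{\pm}|$. Fix $\rho > 0$ so small that on the box $d \leq \rho$ we have $|z| \leq 1$ and $z(p) - F(z)(p) \leq - \frac1{10}$, and both coordinates of $F(z) - DF|_{z_*}(z - z_*)$ have size at most $d/8$. For $z_n$ in the box, (\ref{f:discrete}) becomes
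\[
u^+_{n+1} = u^+_n + S \eps_n (u^+_n + e_n^+), \qquad u^-_{n+1} = u^-_n + S \eps_n (-2 u^-_n + e_n^-), \qquad |e_n^{\pm}| \leq \tfrac18 d_n + o(1).
\]
Take $\eps_0$ so small that $|e_n^{\pm}| \leq \rho/4$, $2 S \eps_n < 1$ and $\eps_{n+1} < \eps_n$ while the orbit is in the box. Then $|u^-_{n+1}| \leq \rho$. Moreover, if $u_n^+ = \pm \rho$, then $\pm u^+_{n+1} > \rho$.

Set $u_0^- = 0$ and let $u_0^+$ range over $I_0 = [-\rho,\rho]$. Suppose $I_n$ is a closed interval of initial values on which $z_0,\dots,z_n$ lie in the box and $u_n^+$ takes both values $\pm \rho$. Then the continuous function $u_{n+1}^+$ takes values above $\rho$ and below $-\rho$ on $I_n$. So it maps some closed subinterval $I_{n+1}$ onto $[-\rho,\rho]$. A point of $\bigcap_n I_n$ gives an orbit which stays in the box forever.

Along this orbit $\eps_{n+1}^{-2} - \eps_n^{-2}$ lies between two positive constants. Hence $\eps_n \to 0$ and $\sum \eps_n = \infty$. Suppose $\bar d = \limsup d_n > 0$. For large $n$ we have $|e_n^{\pm}| \leq \bar d/4$, and so $\limsup |u_n^-| \leq \bar d/8$. If $|u_n^+| \geq \bar d/2$ for some large $n$, then $|u_j^+|$ increases by at least $S \eps_j \bar d/4$ at each step $j \geq n$. This is impossible for a bounded orbit. Therefore $\bar d \leq \bar d/2$, a contradiction. So $z_n \to z_*$, and (\ref{f:discrete}) gives $\eps_{n+1}^{-2} - \eps_n^{-2} \to S/4$.
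\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:main}] Take the orbit of Proposition \ref{p:orbit} and discard the step $n = 0$, so that all $\Phi_n$ are smooth. Set $k_1 = 1$, $t_1 = 0$, and
\[
k_{n+1} = e^{a_n - S \eps_n} k_n, \qquad t_{n+1} = t_n + k_n \int_0^S e^{- \eps_n s} ds.
\]
Let $\varphi_{n,s}$ be the diffeomorphisms generated by $-X$ during step $n$, with $\varphi_{1,0} = \operatorname{id}$ and $\varphi_{n+1,0} = \varphi_{n,S}$. Define
\[
(g_t,H_t) = k_n e^{- \eps_n s} \varphi_{n,s}^* \Phi_n(s) \qquad \text{at } \ t = t_n + k_n \int_0^s e^{- \eps_n s'} ds'.
\]
By the scale invariance of $\mathcal R$ this solves (\ref{f:GRF}) on each interval $[t_n,t_{n+1}]$. The pieces agree at the endpoints, so they form a smooth solution on $[0,T)$, where $T = \lim t_n$.

Proposition \ref{p:orbit} gives
\[
\log k_n \sim -4 (Sn)^{\frac12} \sim - \frac{8}{\eps_n}.
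\]
Hence $\sum k_n < \infty$ and $T < \infty$. Since $a_n$ and $\log(\eps_{n+1}/\eps_n)$ are $O(\eps_n^2)$,
\[
\frac{k_n}{\eps_n} - \frac{k_{n+1}}{\eps_{n+1}} \sim S k_n \sim t_{n+1} - t_n.
\]
Summing, we get $\tau \sim k_n/\eps_n$ for $t \in [t_n,t_{n+1}]$. Therefore
\begin{equation} \label{f:rates}
\eps_n \sim \frac{8}{|\log \tau|}, \qquad k_n \sim \ell^2.
\end{equation}
Also, by (\ref{f:param}) and (\ref{f:close}),
\begin{equation} \label{f:near}
\nm{\Phi_n(s) - (g_{\eps_n},H_{\eps_n})}_{2,0} \leq C \eps_n.
\end{equation}

(1) The fibers of $g_{\eps}$ have length at most $\pi^2 \eps$, and $V \to 1$ away from the poles. Each component of $\{\sin \ga \leq \rho\}$ has diameter $O(\rho + \eps)$. So $(M,g_{\eps}) \to (S^3,\gamma)$. Moreover $\Vol(g_{\eps}) = \pi^2 \eps \int_{S^3} V dV_{\gamma} \sim 2 \pi^4 \eps$. Now apply (\ref{f:rates}) and (\ref{f:near}).

(2) On $\{\sin \ga \geq \frac14\}$ the curvature and torsion of $\Phi_n(s)$ are uniformly bounded, and $|X| \leq C \eps_n$. For $t \in [t_n,t_{n+1}]$ choose $q_t$ with $\varphi_{n,s}(q_t) \in \{\ga = \frac{\pi}2\}$. If $c_1$ is small, then $\varphi_{n,s}$ maps $B_{g_t}(q_t,c_1 \ell)$ into $\{\sin \ga \geq \frac12\}$, and $[t - (c_1 \ell)^2,t]$ meets at most two steps. During these steps the image of the ball moves a distance $O(\eps_n)$, so it remains in $\{\sin \ga \geq \frac14\}$. Thus $|\Rm| + |H|^2 \leq C \ell^{-2}$ on the parabolic ball, and it remains to decrease $c_1$.

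(3) We have $|H_{\eps}|^2 = 6 (4 - 2\eps)/V$, so $\max |H_t|^2 \sim 24 \ell^{-2} = 3 \tau^{-1} |\log \tau|$. By (\ref{f:near}) the curvature of $\Phi_n(s)$ is at most $C \eps_n^{-2}$. By Lemma \ref{l:core}, its metric multiplied by $(\pi \eps_n/4)^{-2}$ converges in $C^2_{loc}$ near $\ga = 0$ to the nonflat metric $g_1^{TN}$, uniformly in $s$. So $\max |\Rm_{g_t}|$ is comparable to
\[
(k_n \eps_n^2)^{-1} \sim 8^{-3} \tau^{-1} |\log \tau|^3.
\]
The point $\ga = 0$ is fixed by $\varphi_{n,s}$, since $X$ is circle invariant. At this scale both the torsion and $X$ tend to zero. So the rescaled flows converge to the static Taub-NUT flow, and the convergence is smooth by parabolic regularity.

(4) Write $\eps = \eps_n$. Tracing (\ref{f:ricci}) shows that $\Phi_{\eps,\eps z}$ has
\[
R = V^{-1} \left( R_{\hat g} - \EE - \tfrac12 \tr_{\hat g} B \right) = 6 + O(\eps r^{-1}), \qquad |H|^2 = 24 + O(\eps r^{-1})
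\]
on $\{\sin \ga \geq \eps\}$. Both quantities are bounded on the rest of $M$, by the first paragraph of the proof of Proposition \ref{p:error}. The correction (\ref{f:close}) changes them by $O(\eps^2 r^{-9/4})$. Hence $\Phi_n(s)$ satisfies
\begin{equation} \label{f:scal}
R - \tfrac1{12} |H|^2 = 4 + O(\eps^{\frac34} r^{-1}).
\end{equation}
The function $\phi = \frac14 \sin \ga$ is smooth on $M$. Since $V \geq 1$ and $V \sin \ga \leq r$,
\[
2 \Delta_{g_{\eps}} \phi - |\N \phi|^2_{g_{\eps}} = \frac1V \left( \frac1{\sin \ga} - \frac32 \sin \ga - \frac1{16} \cos^2 \ga \right) \geq \frac1r - 2.
\]
By (\ref{f:near}), passing to the metric of $\Phi_n(s)$ changes the left side by $O(\eps r^{-1})$. So $R^{H,\phi} > 0$ at $t = 0$ if $\eps_0$ is small. Now evolve $\phi$ by the dilaton flow. Then $(\del_t - \Delta) R^{H,\phi} \geq 0$ by \cite[Proposition 1.1]{Streets}, and positivity is preserved.
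\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}] By Theorem \ref{t:main}(1), the balls in Theorem \ref{t:main}(2) have volume ratio at most $C/|\log \tau|$. The same holds for the corresponding balls in a product with a flat torus. For the entropy bound, test $\mathcal W(g_t,H_t,\cdot,\ell^2)$ on the constant function
\[
f = \log \frac{\Vol(g_t)}{(4 \pi \ell^2)^2} = - \log |\log \tau| + O(1).
\]
The average of $\ell^2 (R - \frac1{12} |H|^2)$ is bounded by (\ref{f:scal}), since $r^{-1} V$ is uniformly bounded in $L^1(S^3)$. The estimate follows.
\end{proof}

\end{document}
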